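\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Id}{Id}
\newcommand{\finpreuve}{\hfill$\blacksquare$\medskip}

\title{Gaussian fluctuations for the volume of random 3-manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the hyperbolic volumes of the mapping torus and of the Heegaard splitting given by a random walk on the mapping class group of a closed surface. Both are known to obey a law of large numbers. We prove that both obey a central limit theorem, and that their difference is tight. The main step is an exponential deviation inequality for the renormalised volume, valid for any process with bounded jumps which makes linear progress with exponential tail in the curve graph.
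\end{abstract}

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge 2$, identified with the boundary of a handlebody $H$, and let $\Mod(S)$ be its mapping class group. An element $\phi\in\Mod(S)$ determines two closed 3-manifolds: the mapping torus $M_\phi$, and the Heegaard splitting $N_\phi$, made of two copies of $H$ glued by $\phi$. We write $\vol$ for the hyperbolic volume, with the convention that it is $0$ for a manifold which is not hyperbolic.

Fix a finitely supported probability measure $\mu$ on $\Mod(S)$, draw independent elements $g_1,g_2,\dots$ with law $\mu$, and put $w_n:=g_1\cdots g_n$. We assume throughout that $\mu$ is \textbf{non-elementary}: the semigroup generated by its support contains two independent pseudo-Anosov classes. The manifolds $M_{w_n}$ and $N_{w_n}$ are the random 3-manifolds of Dunfield and Thurston \cite{DT}.

Dunfield and Thurston conjectured that a random Heegaard splitting is hyperbolic and that its volume grows linearly. Maher proved that both models are hyperbolic with probability tending to one \cite{Ma1,Ma2}. Viaggi \cite{Via} then proved a law of large numbers: when $\mu$ is symmetric and generates $\Mod(S)$, both volumes are $\ell n+o(n)$ for the same constant $\ell>0$. The distribution of the volume has been investigated numerically by Rivin \cite{Riv}, but as far as we know the order and the law of its fluctuations have remained open. We determine them in both models.

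\begin{theorem}\label{th-tori}
There are $\ell>0$ and $\sigma\ge0$ such that
$$\frac{\vol(M_{w_n})-\ell n}{\sqrt n}$$
converges in law to the centred Gaussian of variance $\sigma^2$. Moreover
$$\EE\vol(M_{w_n})=\ell n+O(1),\qquad \Var\vol(M_{w_n})=\sigma^2n+O(\sqrt n).$$
If the identity is a product of elements of the support of $\mu$, for instance if $\mu$ is symmetric, then $\sigma>0$.
\end{theorem}

\begin{theorem}\label{th-heegaard}
Suppose that the support of $\mu$ generates $\Mod(S)$ as a semigroup. Then the sequence $\vol(N_{w_n})-\vol(M_{w_n})$ is tight. In particular $(\vol(N_{w_n})-\ell n)/\sqrt n$ converges in law to the centred Gaussian of variance $\sigma^2>0$.
\end{theorem}

The appendix adds a rate of convergence $O(\log^2n/\sqrt n)$ to Theorem \ref{th-tori}.

Central limit theorems are known for the displacement of $w_n$ in Teichm\"uller space \cite{Hor} and in the curve graph \cite{MS}. They do not give the results above, because the comparisons between volume and distance, such as Brock's \cite{Bro}, lose a multiplicative constant. Viaggi compares the closed manifolds with quasi-Fuchsian ones up to an error $o(n)$, and this is also too coarse.

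Our strategy is the one by which Boulanger and Glorieux \cite{BG} obtain a central limit theorem for the Dirichlet random walk. Building on Mathieu and Sisto \cite{MS}, they point out that bounded jumps and linear progress with exponential tail are enough to make the distance additive up to an error with exponential tail, with no independence assumption. We show that the same two hypotheses have the same consequence for the volume. The absence of independence is useful here, since a mapping torus corresponds to a periodic path.

In \cite{BG} the geometric input is Gromov hyperbolicity. Its role is played here by the following property of the renormalised volume $V(X,Y)$ of the quasi-Fuchsian manifold with conformal boundaries $X$ and $Y$. We denote by $d_\cT$ the Teichm\"uller distance and by $d_\cC$ the distance in the curve graph (see Section \ref{sec-overview}).

\begin{theorem}[exponential decay]\label{th-decay}
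There is $c=c(S)>0$, and for every $R>0$ there is $C>0$, such that whenever $d_\cT(X,X')\le R$ and $d_\cT(Y,Y')\le R$,
$$|V(X,Y')-V(X',Y')-V(X,Y)+V(X',Y)|\le C e^{-c\,d_\cC(X,Y)}.$$
\end{theorem}

This is a form of the inflexibility phenomenon of McMullen \cite{Mc1} and of Brock and Bromberg \cite{BB1}, who obtain exponential estimates for metrics, lengths and Schwarzian derivatives. We prove the version we need by the $L^2$ method of \cite{HK1,BB1}.

Several questions remain. We do not know whether $\sigma>0$ for every non-elementary $\mu$, nor whether a local limit theorem holds. Our proof of Theorem \ref{th-heegaard} uses twists along a pants decomposition, so it does not cover walks on the Torelli group, although Theorem \ref{th-tori} does.

\section{Overview of the article.}\label{sec-overview}

We fix the notation, state the results that we borrow, and outline the proofs. The letters $C,c$ denote positive constants which may change from line to line and never depend on $n$.

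Let $\cT$ be the Teichm\"uller space of $S$ and $\cC$ its curve graph. For $X,Y\in\cT$, let $d_\cC(X,Y)$ be the diameter in $\cC$ of the set of all systoles of $X$ and of $Y$. By \cite{MM}, the graph $\cC$ is Gromov hyperbolic and $d_\cC(X,Y)\le Cd_\cT(X,Y)+C$.

Let $Q(X,Y)$ be the quasi-Fuchsian manifold with conformal boundaries $X$ and $Y$. Its \textbf{width} $W(X,Y)$ is the distance between the two boundary components of its convex core. Let $q(X,Y)$ be the holomorphic quadratic differential on $X$ given by the Schwarzian derivative of the Riemann map from the disc to the component of the domain of discontinuity above $X$. The renormalised volume $V:\cT\times\cT\to\mathbb R$ is smooth, invariant under the diagonal action of $\Mod(S)$, and normalised by $V(X,X)=0$. We only use it through the following facts, in which the constants depend only on $S$.

\begin{enumerate}
\item[(V1)] There is a universal constant $c_0$ such that the derivative of $V(\cdot,Y)$ at $X$, in the direction of a Beltrami differential $\xi$, is $c_0\,\mathrm{Re}\int_Xq(X,Y)\,\xi$. The same holds in the second variable \cite{KS}.
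\item[(V2)] The volume of the convex core of $Q(X,Y)$ differs from $V(X,Y)$ by at most $C$ \cite{Sch}, and is at least $c\,d_\cC(X,Y)-C$ \cite{Bro}.
\item[(V3)] If $\phi$ is pseudo-Anosov then $V(X,\phi^{2k}X)/2k\to\vol(M_\phi)$ as $k\to\infty$, for every $X$ \cite{KM,BB2}.
\item[(V4)] One has $W(X,Y)\ge c\,d_\cC(X,Y)-C$ \cite[Section 7]{BB1}. The bending lamination of the convex core has length at most $C$ \cite{Bri}.
\end{enumerate}
Nehari's bound on the Schwarzian derivative of a univalent map gives $\int_X|q|\le C$. Hence, by (V1),
\begin{equation}\label{eq-lip}
|V(X,Y)-V(X',Y')|\le C\big(d_\cT(X,X')+d_\cT(Y,Y')\big).
\end{equation}

\begin{definition}
A sequence $(Z_n)$ of random points of $\cT$ has \textbf{bounded jumps} if $d_\cT(Z_n,Z_{n+1})\le R$ for some constant $R$ and all $n$. It makes \textbf{linear progress with exponential tail} if there is $\epsilon>0$ such that for all $i<j$
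$$\PP\big(d_\cC(Z_i,Z_j)\le\epsilon(j-i)\big)\le\epsilon^{-1}e^{-\epsilon(j-i)}.$$
\end{definition}

Fix $o\in\cT$ and a systole $\alpha$ of $o$. By \cite[Theorem 1.2]{MT} there is $\epsilon>0$ such that
\begin{equation}\label{eq-progress}
\PP\big(d_\cC(\alpha,w_n\alpha)\le\epsilon n\big)\le\epsilon^{-1}e^{-\epsilon n}\qquad\text{for all }n.
\end{equation}
So $Z_n:=w_no$ has both properties of the definition.

The quantity which replaces the Gromov product is the \textbf{defect}
$$\Psi(X,Y,Z):=V(X,Z)-V(X,Y)-V(Y,Z).$$
Theorem \ref{th-decay} is proved in Section \ref{sec-decay}. In Section \ref{sec-deviation} we deduce from it the following counterpart of the deviation inequality of \cite{BG}.

\begin{proposition}\label{prop-deviation}
Let $(Z_n)_{n\ge0}$ be any sequence of random points of $\cT$ with bounded jumps which makes linear progress with exponential tail. There are $C,c>0$ such that for all $n,m,t\ge0$
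$$\PP\big(|\Psi(Z_0,Z_n,Z_{n+m})|>t\big)\le Ce^{-ct}.$$
\end{proposition}

This is what is needed to apply the next theorem to $V(o,w_no)$.

\begin{theorem}[{\cite[Lemma 3.4, Theorems 4.1 and 4.2]{MS}}]\label{th-ms}
Let $f_n$ be a function of the first $n$ terms of an i.i.d.\ sequence, and let $\theta$ be the shift. Suppose that $f_1\in L^2$ and that $f_{n+m}-f_n-f_m\circ\theta^n$ is bounded in $L^2$ uniformly in $n,m$. Then there are $\ell\in\mathbb R$ and $\sigma\ge0$ such that $\EE f_n=\ell n+O(1)$, $\Var(f_n)/n\to\sigma^2$, and $(f_n-\ell n)/\sqrt n$ converges in law to the centred Gaussian of variance $\sigma^2$.
\end{theorem}

Section \ref{sec-asymptotic} passes to closed manifolds. For mapping tori we extend the path periodically and use (V3). For Heegaard splittings we look for a large random multitwist near each end of the word $w_n$. Drilling out the twisting curves changes the volume by a bounded amount, and cuts the manifold into two bounded pieces and a long one. The long piece also arises by drilling a mapping torus.

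\section{Exponential decay Theorem}\label{sec-decay}

\subsection{Reduction to an estimate on the Schwarzian derivative.}

Write $Q:=Q(X,Y)=\HH^3/\Gamma$, and let $\Omega_X,\Omega_Y$ be the two components of the domain of discontinuity. We put $\infty$ in the limit set, so that both lie in $\CC$. A Beltrami differential on $X$ or on $Y$ is viewed as a bounded function $\nu$ on $\CC$ which vanishes outside $\Omega_X$, respectively $\Omega_Y$, and satisfies $\nu(\gamma w)\overline{\gamma'(w)}=\nu(w)\gamma'(w)$ for $\gamma\in\Gamma$.

When $Y$ moves in the direction $\nu$, the derivative of $q(X,Y)$ is $-\frac6\pi\varphi_\nu\,dz^2$, where
$$\varphi_\nu(z):=\int_{\Omega_Y}\frac{\nu(w)}{(z-w)^4}\,dA(w),\qquad z\in\Omega_X,$$
and $dA$ is the Euclidean area. This is the classical formula for the derivative of the Bers embedding \cite{Bers}.

\begin{proposition}\label{prop-schwarz}
There is $C=C(S)$ such that if $W:=W(X,Y)\ge1$, then for every Beltrami differential $\nu$ on $Y$,
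$$\int_X|\varphi_\nu|\le Ce^{-W/2}\|\nu\|_\infty.$$
\end{proposition}

\textbf{Proof of (Proposition \ref{prop-schwarz} $\Rightarrow$ Theorem \ref{th-decay}).} Let $X_s$ and $Y_t$ be the unit speed Teichm\"uller geodesics from $X$ to $X'$ and from $Y$ to $Y'$. Their tangent vectors are Beltrami differentials of norm $1$. By (V4), there is $C_R$ such that $W(X_s,Y_t)\ge c\,d_\cC(X,Y)-C_R$ for all $s,t$.

If this lower bound is less than $1$, then $d_\cC(X,Y)$ is bounded in terms of $R$ and the theorem follows from \eqref{eq-lip}. Otherwise (V1) and Proposition \ref{prop-schwarz} give
$$|\partial_t\partial_sV(X_s,Y_t)|\le Ce^{-W(X_s,Y_t)/2},$$
and we integrate in $s$ and $t$. \finpreuve

\subsection{Interlude: extending a Beltrami differential to $Q$.}

We recall the visual extension used in \cite{Mc1,BB1}, in coordinates which make its properties easy to check. Let $(z,t)$, with $z=x+iy$ and $t>0$, be the upper half-space coordinates, oriented by $(x,y,t)$. For $w\in\CC$ let
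$$u_w(z,t):=\frac{\bar z-\bar w}{|z-w|^2+t^2}.$$
This is the horizontal coordinate of the image of $(z,t)$ under the isometry which extends $z\mapsto1/(z-w)$. The vertical coordinate of that image is $h_w:=t/(|z-w|^2+t^2)$. For a Beltrami differential $\nu$ on $X$ or on $Y$, define
$$\eta_\nu:=\int_\CC\nu(w)\,du_w\otimes du_w\,dA(w).$$

We regard $\eta_\nu$ as a $1$-form with values in the complexified cotangent bundle, the values being the second factor. The wedge product of two such forms is the scalar $2$-form obtained by contracting the values with the complex bilinear extension of the hyperbolic metric. All norms are hyperbolic and Hermitian, so that $|\eta\wedge\eta'|\le|\eta||\eta'|$.

\begin{lemma}\label{lem-equation}
The tensor $\eta_\nu$ descends to $Q$ and satisfies $|\eta_\nu|\le2\pi\|\nu\|_\infty$. For any two Beltrami differentials $\xi,\nu$,
\begin{equation}\label{eq-closed}
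d(\eta_\xi\wedge\eta_\nu)=0,\qquad d(\eta_\nu\wedge\overline{\eta_\nu})=-2i\,|\eta_\nu|^2\,d\mathrm{vol}.
\end{equation}
\end{lemma}

\textbf{Proof.} Since $|dz\otimes dz|=2t^2$, we have $|du_w\otimes du_w|=2h_w^2$. As $\int h_w^2\,dA(w)=\pi$, the bound follows. The covariant derivatives of $du_w\otimes du_w$ are likewise $O(h_w^2)$, so we may differentiate under the integral.

For a M\"obius map $\gamma$, the function $1/(\gamma z-\gamma w)$ of $z$ equals $\gamma'(w)^{-1}/(z-w)$ plus a constant. Hence $\gamma^*du_{\gamma w}=\gamma'(w)^{-1}du_w$. For $\gamma\in\Gamma$ we also have $\nu(\gamma w)|\gamma'(w)|^2=\nu(w)\gamma'(w)^2$, so $\gamma^*\eta_\nu=\eta_\nu$.

For the hyperbolic metric, $\nabla dz=(dz\otimes dt+dt\otimes dz)/t$ and $*dz=i\,t^{-1}dt\wedge dz$. Therefore
$$d^\nabla(dz\otimes dz)=(t^{-1}dt\wedge dz)\otimes dz=-i*(dz\otimes dz).$$
This equation is linear and invariant under orientation preserving isometries, so $d^\nabla\eta_\nu=-i*\eta_\nu$. Both identities in \eqref{eq-closed} now follow from $d(\eta\wedge\eta')=d^\nabla\eta\wedge\eta'-\eta\wedge d^\nabla\eta'$ and $(*\eta)\wedge\eta'=\eta\wedge*\eta'$. \finpreuve

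We next describe these forms near the boundary of the compact manifold $\overline Q:=Q\cup X\cup Y$. The first statement is closely related to McMullen's quasi-Fuchsian reciprocity \cite{Mc2}.

\begin{lemma}\label{lem-boundary}
Let $\nu$ be a Beltrami differential on $Y$ and $\xi$ a continuous one on $X$. Then $\eta_\xi\wedge\eta_\nu$ extends continuously to $X\subset\overline Q$, with value $\frac{4\pi i}3\,\xi\varphi_\nu\,dx\wedge dy$. The form $\eta_\nu\wedge\overline{\eta_\nu}$ extends continuously by $0$.
\end{lemma}

\textbf{Proof.} We work with Euclidean coefficients near a point of $\Omega_X$. Since $\nu$ vanishes near this point, $\eta_\nu$ is continuous up to $t=0$. There $du_w=-dz/(z-w)^2$, so the boundary value of $\eta_\nu$ is $\varphi_\nu\,dz\otimes dz$.

For $\eta_\xi$, the change of variable $w=z+ta$ gives
$$t^2\eta_\xi=\int_\CC\xi(z+ta)\,\frac{(d\bar z+2\bar a\,dt-\bar a^2dz)^{\otimes2}}{(1+|a|^2)^4}\,dA(a).$$
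By dominated convergence we may replace $\xi(z+ta)$ by $\xi(z)$ in the limit $t\to0$. The terms containing a positive power of $\bar a$ then integrate to zero. So $t^2\eta_\xi$ extends continuously with value $\frac\pi3\xi\,d\bar z\otimes d\bar z$.

The hyperbolic contraction of covectors is $t^2$ times the Euclidean one. This gives the second statement at once. It gives the first because the Euclidean contraction of $d\bar z$ with $dz$ is $2$, and $d\bar z\wedge dz=2i\,dx\wedge dy$. \finpreuve

\subsection{Proof of Proposition \ref{prop-schwarz}.}

Let $K$ be the convex core, and let $E_X,E_Y$ be the closures of the two components of its complement. Put
$$s_X:=\min\big(d(\cdot,E_X),W\big),\qquad s_Y:=\min\big(d(\cdot,E_Y),W\big).$$
Since $d(E_X,E_Y)=W$, we have $s_X+s_Y\ge W$ everywhere and $s_Y=W$ on $E_X$.

\begin{lemma}\label{lem-weighted}
For $\nu$ on $Y$ we have $\int_Ke^{s_Y}|\eta_\nu|^2\le C\|\nu\|_\infty^2$. The same holds with $X$ in place of $Y$.
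\end{lemma}

\textbf{Proof of (Lemma \ref{lem-weighted} $\Rightarrow$ Proposition \ref{prop-schwarz}).} Let $\xi$ be a continuous Beltrami differential on $X$. The Lipschitz function $\chi:=s_Y/W$ equals $0$ on $E_Y$ and $1$ on $E_X$, and $|d\chi|\le1$. Apply Stokes' formula to $\chi\,\eta_\xi\wedge\eta_\nu$, cutting $Q$ along surfaces which converge smoothly to $X$ in $\overline Q$. By Lemmas \ref{lem-equation} and \ref{lem-boundary},
$$\frac{4\pi}3\Big|\int_X\xi\varphi_\nu\Big|=\Big|\int_Kd\chi\wedge\eta_\xi\wedge\eta_\nu\Big|\le e^{-W/2}\int_Ke^{s_X/2}|\eta_\xi|\;e^{s_Y/2}|\eta_\nu|.$$
By the Cauchy-Schwarz inequality and Lemma \ref{lem-weighted}, the right-hand side is at most $Ce^{-W/2}\|\xi\|_\infty\|\nu\|_\infty$. It remains to take the supremum over continuous $\xi$ with $\|\xi\|_\infty\le1$. \finpreuve

\textbf{Proof of Lemma \ref{lem-weighted}.} Let $B$ be the set of points of $E_Y$ within distance $1$ of $K$. The surface of $E_Y$ at distance $r$ from $K$ has area $(4g-4)\pi\cosh^2r+L\sinh r\cosh r$, where $L$ is the length of the bending lamination on that side. By (V4), $B$ has volume at most $C(S)$.

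Let $f:=e^{s_Y}$ outside $E_Y$, and $f:=\max(0,1-d(\cdot,K))$ on $E_Y$. This function is Lipschitz, vanishes near $Y$ and is constant on $E_X$. We have $|df|\le1$ on $B$, $|df|\le f$ on $K$, and $df=0$ elsewhere. Apply Stokes' formula to $f\,\eta_\nu\wedge\overline{\eta_\nu}$. By Lemma \ref{lem-boundary} there is no boundary term, so \eqref{eq-closed} gives
$$2\int_Qf|\eta_\nu|^2\le\int_Q|df|\,|\eta_\nu|^2\le\int_B|\eta_\nu|^2+\int_Kf|\eta_\nu|^2.$$
The last integral is finite because $K$ is compact. Subtracting it, we get
$$\int_Kf|\eta_\nu|^2\le\int_B|\eta_\nu|^2\le4\pi^2\vol(B)\,\|\nu\|_\infty^2.$$
The argument for $X$ is symmetric. \finpreuve

\section{Deviation inequality for the volume}\label{sec-deviation}

This section proves Proposition \ref{prop-deviation}. We isolate a deterministic statement, which will be used again for periodic paths.

\begin{lemma}\label{lem-morse}
For all $R,\epsilon>0$ there is $C$ with the following property. Let $(X_i)_{i\in I}$ be a sequence in $\cT$, indexed by an interval $I\ni0$ of integers, with $d_\cT(X_i,X_{i+1})\le R$. Let $T\ge0$ be an integer such that
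$$d_\cC(X_i,X_j)\ge\epsilon(j-i)\qquad\text{whenever }i<0\le j\text{ and }j-i>T.$$
Then $|\Psi(X_a,X_0,X_b)|\le C(T+1)$ for all $a\le0\le b$ in $I$.
\end{lemma}

\textbf{Proof of (Lemma \ref{lem-morse} $\Rightarrow$ Proposition \ref{prop-deviation}).} Put $X_i:=Z_{n+i}$ for $-n\le i\le m$. Let $T$ be the largest value of $j-i$ among the pairs $i<0\le j$ with $d_\cC(X_i,X_j)<\epsilon(j-i)$, and $T:=0$ if there is no such pair. At most $k$ pairs $i<0\le j$ satisfy $j-i=k$. So for $t\ge1$
\begin{equation}\label{eq-T}
\PP(T\ge t)\le\epsilon^{-1}\sum_{k\ge t}ke^{-\epsilon k}\le Ce^{-ct},
\end{equation}
and the lemma concludes. \finpreuve

\textbf{Proof of Lemma \ref{lem-morse}.} To a rectangle $[i,i']\times[j,j']$ with integer corners, associate the number
$$[i,i';j,j']:=V(X_i,X_{j'})-V(X_{i'},X_{j'})-V(X_i,X_j)+V(X_{i'},X_j).$$
This number is additive under subdivision of the rectangle. Since $V(X_0,X_0)=0$, the defect $\Psi(X_a,X_0,X_b)$ equals $[a,0;0,b]$.

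Split this rectangle into its intersection with $[-T,0]\times[0,T]$ and unit squares. By \eqref{eq-lip} the first part contributes at most $CRT$. Each remaining square $[i,i+1]\times[j,j+1]$ has $i<0\le j$ and $j-i>T$. By Theorem \ref{th-decay} it contributes at most $Ce^{-c\epsilon(j-i)}$. The total contribution of these squares is therefore at most $C\sum_{k\ge1}ke^{-c\epsilon k}$. \finpreuve

\section{Asymptotic behaviour of the volumes}\label{sec-asymptotic}

From now on $Z_n=w_no$ and $V_n:=V(Z_0,Z_n)$.

\subsection{The quasi-Fuchsian volumes.}

\begin{proposition}\label{prop-qf}
The conclusions of Theorem \ref{th-tori} hold with $V_n$ in place of $\vol(M_{w_n})$. Moreover $\sqrt{\Var V_n}=\sigma\sqrt n+O(1)$.
\end{proposition}

\textbf{Proof.} By invariance of $V$, we have $V_m\circ\theta^n=V(Z_n,Z_{n+m})$. Hence
$$V_{n+m}-V_n-V_m\circ\theta^n=\Psi(Z_0,Z_n,Z_{n+m}),$$
which is bounded in $L^2$ by Proposition \ref{prop-deviation}. As $V_1$ is bounded, Theorem \ref{th-ms} applies. The constant $\ell$ is positive by (V2) and \eqref{eq-progress}.

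Let $\sigma_n:=\sqrt{\Var V_n}$. The variables $V_n$ and $V_n\circ\theta^n$ are independent with the same law, so $|\sigma_{2n}-\sqrt2\,\sigma_n|\le C$. Dividing by $\sqrt{2n}$ and summing along $n,2n,4n,\dots$ gives $|\sigma_n/\sqrt n-\sigma|\le C/\sqrt n$.

For the positivity of $\sigma$ we adapt an argument of \cite{MS}. Suppose that $\mu^{*p}(\Id)=2\rho>0$, and write $\mu^{*p}=\rho\,\delta_{\Id}+(1-\rho)\mu'$. The measure $\mu'$ has the same support as $\mu^{*p}$, so it is non-elementary. By what we have just proved, its walk $w'_k$ satisfies $\EE V(o,w'_ko)=\ell'k+O(1)$ with $\ell'>0$. Now $w_{pn}$ has the law of $w'_B$, where $B$ is an independent binomial variable with parameters $n$ and $1-\rho$. Conditioning on $B$,
$$\Var V_{pn}\ge\Var\big(\ell'B+O(1)\big)=\ell'^2\rho(1-\rho)\,n+O(\sqrt n).$$
Thus $\sigma>0$. \finpreuve

\subsection{Proof of Theorem \ref{th-tori}.}

The theorem follows from Proposition \ref{prop-qf} and the next statement, which shows that $\vol(M_{w_n})-V_n$ is bounded in $L^2$.

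\begin{proposition}\label{prop-tori}
There are $C,c>0$ such that for all $n$ and $t$,
$$\PP\big(|\vol(M_{w_n})-V_n|>t\big)\le Ce^{-ct}.$$
\end{proposition}

\textbf{Proof.} By (V3) and \eqref{eq-lip}, both terms are at most $Cn$ in absolute value. It is therefore enough to prove the bound $Ce^{-ct}+Ce^{-cn}$ for large $n$.

Put $\phi:=w_n$. Extend $w_0=\Id,w_1,\dots,w_n$ to a sequence $(v_i)_{i\in\ZZ}$ by the rule $v_{i+n}=\phi v_i$, and set
$$X_i:=v_io,\qquad d(i,j):=d_\cC(v_i\alpha,v_j\alpha)\le d_\cC(X_i,X_j).$$
We have $d(i,i+1)\le R'$ for some constant $R'$. If $0<j-i\le n$, then $v_i^{-1}v_j$ is a product of $j-i$ distinct increments, so \eqref{eq-progress} applies to $d(i,j)$.

To handle larger gaps we use the local-to-global property of quasi-geodesics \cite[Chapter 5]{GH}. Given $\delta,\epsilon,R'$, there are $k_0,\epsilon',C_0>0$ with the following property. If a sequence $(x_k)$ in a $\delta$-hyperbolic geodesic space satisfies
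$$\epsilon|k-k'|\le d(x_k,x_{k'})\le R'|k-k'|\qquad\text{for }|k-k'|\le k_0,$$
then $d(x_k,x_{k'})\ge\epsilon'|k-k'|-C_0$ for all $k,k'$. We take for $\delta$ the hyperbolicity constant of $\cC$.

Put $C_1:=C_0+2R'+2\epsilon'$, fix an integer $k_1\ge\max(k_0,2C_1/\epsilon')$, and let $m:=\lfloor n/k_1\rfloor$. Let $A$ be the event that $d(i,j)\ge\epsilon(j-i)$ whenever $m\le j-i\le n$. By periodicity it involves at most $n^2$ pairs, so $\PP(A^c)\le Ce^{-cn}$.

On $A$, the property above applies to $x_k:=v_{km}\alpha$ in the space $(\cC,d_\cC/m)$, which is still $\delta$-hyperbolic. Rounding $i$ and $j$ to multiples of $m$, we obtain $d(i,j)\ge\epsilon'(j-i)-C_1m$ for all $i<j$. In particular
$$d(i,j)\ge\tfrac12\epsilon'(j-i)\qquad\text{for }j-i\ge n.$$
So $\phi$ has an unbounded orbit in $\cC$, and is pseudo-Anosov.

Let $T$ be the largest value of $j-i\le n$ among the pairs $i<0\le j$ with $d(i,j)<\epsilon(j-i)$, and $T:=0$ if there is none. It satisfies \eqref{eq-T}. On $A$, Lemma \ref{lem-morse} applies with $\min(\epsilon,\epsilon'/2)$ in place of $\epsilon$. Taking $a=-kn$ and $b=n$, and using the invariance of $V$, we get for every $k\ge0$
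$$|V(o,\phi^{k+1}o)-V(o,\phi^ko)-V(o,\phi o)|\le C(T+1).$$
Averaging over $k$ and using (V3) yields $|\vol(M_\phi)-V_n|\le C(T+1)$ on $A$. \finpreuve

\subsection{Proof of Theorem \ref{th-heegaard}.}

By Proposition \ref{prop-tori}, it suffices to show that $\vol(N_{w_n})-V_n$ is tight.

Let $\cD\subset\cC$ be the set of curves bounding a disc in $H$. We view $N_\phi$ as $S\times[0,1]$ with two handlebodies attached, whose disc sets are $\cD$ at the bottom and $\phi\cD$ at the top. For subsets of $\cC$, the notation $d_\cC$ stands for the minimal distance. Maher \cite{Ma1} proved that, under the assumption of the theorem,
\begin{equation}\label{eq-maher}
d_\cC(\cD,w_n\cD)\to\infty\quad\text{in probability.}
\end{equation}

Fix a pants decomposition $P$ of $S$, with $\kappa:=3g-3$ curves. For $k\in\ZZ^\kappa$, let $\tau^k$ be the product of the $k_i$-th powers of the Dehn twists along these curves. Call $(a,b,c)\in\Mod(S)^3$ \textbf{separated} if the three distances $d_\cC(\cD,aP)$, $d_\cC(P,bP)$ and $d_\cC(P,c\cD)$ are at least $3$.

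\begin{lemma}\label{lem-drill}
There is a finite function $F$ on $\Mod(S)^2$ with the following property. Let $(a,b,c)$ be separated, and let the $2\kappa$ coordinates of $k,k'$ be independent and uniform in a set of $J$ integers. Then, with probability at least $1-3\kappa(128\kappa+1)/J$,
$$\big|\vol(N_{a\tau^kb\tau^{k'}c})-\vol(M_{\tau^kb})\big|\le F(a,c).$$
\end{lemma}

The point is that $F$ does not depend on $b$.

\medskip
\textbf{Proof of (Lemma \ref{lem-drill} $\Rightarrow$ Theorem \ref{th-heegaard}).} Fix $\beta>0$. We choose parameters $J,p,r,m,t$ in this order, all independent of $n$. First take $J$ such that $3\kappa(128\kappa+1)/J\le\beta$.

Since the support of $\mu$ generates $\Mod(S)$ as a semigroup, the identity is a word in this support, of some length $p_0\ge1$. Each $\tau^k$ is also such a word, so $\tau^{p_0k}$ is a word whose length is a multiple of $p_0$. Padding with the identity, we find $p$ and $\rho>0$ such that $\mu^{*p}\ge\rho\,\upsilon$, where $\upsilon$ is the law of $\tau^k$ for $k$ uniform in $\{p_0,2p_0,\dots,Jp_0\}^\kappa$. Take $r$ such that $2(1-\rho)^r\le\beta$.

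Consider the $r$ consecutive blocks of $p$ increments which follow the first $m$ increments, and the $r$ blocks which precede the last $m$ increments. For large $n$ these blocks are disjoint. On an enlarged probability space we can mark each block with probability $\rho$, independently, so that the product of a marked block has law $\upsilon$. Outside an event of probability $\beta$, each of the two groups contains a marked block. Selecting the first marked block of each group, we write
$$w_n=a\,\tau^k\,b\,\tau^{k'}c.$$
Given the marks and all increments outside the two selected blocks, the triple $(a,b,c)$ is determined, while $k$ and $k'$ are independent and uniform.

We have $a=w_ma'$, where $a'$ is a product of at most $rp$ increments. Hence
$$d_\cC(\cD,aP)\ge d_\cC(\cD,w_m\cD)-d_\cC(\cD,a'P)-1,$$
and $d_\cC(\cD,a'P)$ is bounded independently of $m$. Similarly $c=c'\tilde w$, where $\tilde w$ is the product of the last $m$ increments, and
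$$d_\cC(P,c\cD)\ge d_\cC(\cD,\tilde w\cD)-d_\cC(\cD,c'^{-1}P)-1.$$
By \eqref{eq-maher} we can fix $m$ so that both distances are at least $3$ outside an event of probability $\beta$.

Put $L:=m+rp$. The element $\tau^kb$ is one of $r^2$ products $\psi=g_{i+1}\cdots g_j$, whose indices are deterministic and satisfy $i\le L$ and $j\ge n-L$. Each $\psi$ has the law of $w_{j-i}$. By Proposition \ref{prop-tori} and \eqref{eq-progress}, we can fix $t$ so that for all large $n$, outside an event of probability $\beta$, all these products satisfy
$$|\vol(M_\psi)-V(Z_i,Z_j)|\le t\qquad\text{and}\qquad d_\cC(P,\psi P)\ge3.$$
Note that $d_\cC(P,\tau^kbP)=d_\cC(P,bP)$, and that $|V(Z_i,Z_j)-V_n|\le CL$ by \eqref{eq-lip}.

Outside the three exceptional events, $(a,b,c)$ is therefore separated. We apply Lemma \ref{lem-drill} conditionally on the marks and on the increments outside the selected blocks. For large $n$, with probability at least $1-4\beta$,
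$$|\vol(N_{w_n})-V_n|\le\max F(a,c)+t+CL,$$
where the maximum is over the finitely many pairs of products of at most $L$ elements of the support. This bound does not depend on $n$, which proves tightness. \finpreuve

\textbf{Proof of Lemma \ref{lem-drill}.} The decomposition below is the one used by Feller, Sisto and Viaggi \cite{FSV}. Let $U$ be the complement in $N_{abc}$ of the link $(aP\times\{1/3\})\cup(abP\times\{2/3\})$. Let $U'$ be the complement in $M_b$ of the copy of $P$ in a fibre.

Cut $U$ along the two level surfaces. We obtain three pieces:
\begin{itemize}
\item a handlebody with disc set $\cD$, with $aP$ removed from its boundary;
\item the product $S\times[0,1]$, with $P\times\{0\}$ and $bP\times\{1\}$ removed;
\item a handlebody with disc set $c\cD$, with $P$ removed from its boundary.
\end{itemize}
Cutting $U'$ along the fibre gives the second piece again.

Since $(a,b,c)$ is separated, these pieces are acylindrical pared manifolds. Indeed, an essential disc, annulus or M\"obius band in a handlebody can be made disjoint from some compressing disc, and $P$ and $bP$ have no curve in common. By Thurston's hyperbolisation theorem \cite{Mor}, each piece has a complete hyperbolic metric of finite volume whose boundary is a union of totally geodesic thrice-punctured spheres (see \cite{FSV}). Call their volumes $h(a)$, $u(b)$ and $h'(c)$. Thrice-punctured spheres are rigid, so the pieces glue isometrically. Thus $U$ and $U'$ are complete hyperbolic manifolds, with
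$$\vol(U)=h(a)+u(b)+h'(c),\qquad\vol(U')=u(b).$$

On each cusp torus, let $\mathsf m$ be the meridian of the removed curve and $\mathsf l$ the longitude given by the level surface. Twisting $j$ times along the curve amounts to filling the slope $\mathsf m+j\mathsf l$, for a suitable orientation of $\mathsf l$. So $N_{a\tau^kb\tau^{k'}c}$ is a Dehn filling of $U$, and $M_{\tau^kb}$ is a Dehn filling of $U'$, where on each cusp $j$ is the corresponding coordinate of $k$ or $k'$.

The normalised length $\hat L$ of a slope is its Euclidean length divided by the square root of the area of the cusp torus. We use the following theorem of Hodgson and Kerckhoff \cite[Theorems 1.2 and 5.12]{HK2}, with weakened constants. \emph{If the slopes chosen on the cusps of a finite volume hyperbolic 3-manifold satisfy $\sum\hat L_i^{-2}\le1/64$, then the filled manifold is hyperbolic, and the two volumes differ by at most $1$.}

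Scale a cusp torus so that $\mathsf l=1$ and $\mathsf m=x+iy$ in $\CC$, with $y\ne0$. Then
$$\hat L(\mathsf m+j\mathsf l)^2=\frac{(x+j)^2+y^2}{|y|}\ge2|x+j|.$$
Whatever the shape of the torus, at most $128\kappa+1$ integers $j$ give $\hat L^2<128\kappa$. The manifolds $U$ and $U'$ do not depend on $k,k'$, and they have $2\kappa$ and $\kappa$ cusps. With the announced probability, all $3\kappa$ slopes thus satisfy $\hat L^2\ge128\kappa$, and the theorem applies to both fillings. The lemma follows with $F(a,c):=h(a)+h'(c)+2$, and $F:=0$ when these volumes are not defined. \finpreuve

\appendix

\section{The rate of convergence.}

Theorem \ref{th-decay} also shows that the volume is close to a sum of weakly dependent terms. This makes Theorem \ref{th-tori} quantitative.

\begin{proposition}
Suppose that $\sigma>0$. For $n\ge2$, the $1$-Wasserstein distance between the law of $(\vol(M_{w_n})-\ell n)/(\sigma\sqrt n)$ and the standard Gaussian is at most $C\log^2n/\sqrt n$.
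\end{proposition}

\textbf{Proof.} Let $L:=\lceil A\log n\rceil$, where $A$ is a large constant. For $0\le i<n$ put
$$j_i:=\min(i+L,n),\qquad\zeta_i:=V(Z_i,Z_{j_i})-V(Z_{i+1},Z_{j_i}).$$
These variables are uniformly bounded by \eqref{eq-lip}, and $\zeta_i$ depends only on $g_{i+1},\dots,g_{j_i}$.

We have $V_n=\sum_i\big(V(Z_i,Z_n)-V(Z_{i+1},Z_n)\big)$. With the notation of Section \ref{sec-deviation} for the sequence $(Z_i)$, this gives
$$V_n-\sum_i\zeta_i=\sum_i\sum_{j_i\le j<n}[i,i+1;j,j+1].$$
Every term has $j-i\ge L$. By Theorem \ref{th-decay} and \eqref{eq-progress}, its $L^2$ norm is at most $Ce^{-c(j-i)}$. For $A$ large, the double sum is therefore bounded in $L^2$. By Propositions \ref{prop-qf} and \ref{prop-tori}, the sum $\Sigma:=\sum_i\zeta_i$ is at bounded $L^2$ distance from $\vol(M_{w_n})$, has mean $\ell n+O(1)$, and has standard deviation $s=\sigma\sqrt n+O(1)$.

We conclude with Stein's method for dependency neighbourhoods \cite[Section 3.2]{Ross}. For a sum of $n$ uniformly bounded variables with dependency neighbourhoods of size at most $D$, it bounds the Wasserstein distance between $(\Sigma-\EE\Sigma)/s$ and the standard Gaussian by
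$$C\big(D^2n/s^3+D^{3/2}\sqrt n/s^2\big).$$
Here $D\le2L$, so this is $O(\log^2n/\sqrt n)$. Replacing $\Sigma$, $\EE\Sigma$ and $s$ by $\vol(M_{w_n})$, $\ell n$ and $\sigma\sqrt n$ costs $O(1/\sqrt n)$. \finpreuve

\end{document}
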